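\documentclass[11pt,reqno]{amsart}

\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{dsfont}
\usepackage{hyperref}
\usepackage{tikz-cd}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\kk}{\Bbbk}
\newcommand{\unit}{\mathds{1}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\Z}{\mathcal{Z}}
\newcommand{\YD}{\mathcal{YD}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\iHom}{\underline{\mathrm{Hom}}}
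\newcommand{\iEnd}{\underline{\mathrm{End}}}
\newcommand{\Rep}{\mathrm{Rep}}
\newcommand{\Vect}{\mathrm{Vect}}
\newcommand{\FP}{\mathrm{FPdim}}
\newcommand{\ra}{\mathrm{ra}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\ev}{\mathrm{ev}}

\title[Triangular decompositions and Witt classes]{Triangular Decompositions and Witt Classes of Factorizable Hopf Algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $H$ be a finite-dimensional factorizable ribbon Hopf algebra over an
algebraically closed field of characteristic zero. We prove that a Drinfeld
twist of $H$ has a triangular decomposition whose middle factor is a
semisimple factorizable Hopf algebra. Consequently, every modular tensor
category with a fiber functor is Witt equivalent to a semisimple one. We also
characterize these categories: they are the modular categories of
Yetter--Drinfeld modules over Hopf algebras in modular fusion categories that
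have a fixed-point-free braided autoequivalence. The triangular decomposition
itself exists for every factorizable Hopf algebra, in every characteristic.
\end{abstract}

\maketitle


\section{Introduction}

The base field $\kk$ is algebraically closed, and Hopf algebras and their
modules are finite-dimensional. Let $\C$ be a nondegenerate braided finite
tensor category. A commutative simple algebra $A$ in $\C$ gives a
nondegenerate category $\C_A^{\loc}$ of local modules, which has the same Witt
class as $\C$ \cite{DMNO,LW2,SY,YS}. A central question is whether $A$ can be
chosen so that $\C_A^{\loc}$ is semisimple; see \cite[Question~6.25]{LW2} and
\cite[Question~7.20]{SY}. Ostrik and Utiralova \cite{OU} found a
counterexample over $\mathbb C$. It has irrational Frobenius--Perron
dimension, so it leaves the question open for factorizable ribbon Hopf
algebras, the classical source of nonsemisimple modular categories. In
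characteristic $p>2$, Yadav, Wang and Zhang \cite{YWZ} showed that such a Hopf
algebra can have a Witt class with no semisimple representative.

We prove that this never happens in characteristic zero, and we deduce it
from a structure theorem. For a factorizable Hopf algebra $(H,R)$, let $H_-$
and $H_+$ be the Hopf subalgebras spanned by the left and right tensorands of
$R$. The Hopf algebra
\[
  H':=(H_+\cap H_-)^{*\,\mathrm{cop}}
\]
is a quotient of both $H_+$ and $H_-$, and it is again factorizable
(Lemma~\ref{lem:reduction}). The sequence $H,H',H'',\dots$ stabilizes at a
factorizable Hopf algebra $T$ with $T_+=T_-=T$. We call $T$ the \emph{Cartan
part} of $H$. The Cartan part of a Drinfeld double is $\kk$. For a
factorizable small quantum group with its standard $R$-matrix, it is the group
algebra of the finite torus.

\begin{theorem}[Main theorem]\label{thm:main}
Let $H$ be a factorizable Hopf algebra with Cartan part $T$, and set
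$\C=\Rep(H)$.
\begin{enumerate}
  \item There is a commutative simple algebra $A$ in $\C$ with a braided
  equivalence
  \[
    \C_A^{\loc}\simeq\Rep(T),
  \]
  such that the inclusion $\C_A^{\loc}\subseteq\C_A$ has a tensor retraction.
  \item There is a Hopf algebra $B$ in $\Rep(T)$ with a braided equivalence
  \[
    \C\simeq{}^B_B\YD\bigl(\Rep(T)\bigr).
  \]
  Moreover, $H$ has a Drinfeld twist $L$ with $L_+=B\#T$ and $L_+\cap L_-=T$,
  and there is a subalgebra $B_-\subseteq L_-$ for which the multiplication
  \[
    B_-\otimes T\otimes B\longrightarrow L
  \]
  is bijective. In particular, $\dim H=\dim T\cdot(\dim B)^2$.
  \item The antipode of $T$ satisfies $S^4=\id$. If $H$ is ribbon, then it
  satisfies $S^2=\id$. If $H$ is ribbon and $\dim H\neq0$ in $\kk$, then $T$
  is semisimple and cosemisimple.
\end{enumerate}
\end{theorem}

Thus, in characteristic zero, every factorizable ribbon Hopf algebra arises up
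to twist from a semisimple one by Majid's double bosonization \cite{Maj}, the
construction that builds a small quantum group from its torus. Laugwitz and
Walton \cite{LW1} used the categorical form of this construction to produce
modular categories. Theorem~\ref{thm:main} is a converse for the categories
that have a fiber functor. It assumes no grading on $H$ and nothing about its
coradical.

We collect background in \S\ref{sec:preliminaries} and prove the theorem in
\S\ref{sec:main-theorem}. The idea is as follows. The Hopf subalgebras $H_+$
and $H_-$ define two commutative algebras in $\C$, and both have $\Rep(H')$ as
their category of local modules. Iteration gives commutative algebras $A$ and
$A_-$ whose local modules form $\Rep(T)$. The key step is to show that the
category of $(A_-,A)$-bimodules is also $\Rep(T)$. This follows from two
formulas, which compute the relative Deligne product of $\Rep(H_+)$ and
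$\Rep(H_-)$ in the two possible orders. Tensoring with $A_-$ then gives the
retraction in Part~(1), and Tannaka reconstruction gives Part~(2). For
Part~(3), we use the triangular decomposition to project a pivotal element of
$L$ to $T$. A fixed-point-free automorphism of $T$ forces the projection to be
central.

The subalgebras $H_\pm$ are classical; see \cite{RS,Rad1,Sch,Nat}. The
passage from $H$ to $H'$ is modelled on the Cayley transform of a classical
$r$-matrix, due to Belavin--Drinfeld and Semenov-Tian-Shansky \cite{BD,STS};
see also \cite{HY}, and \cite{Neg} for Belavin--Drinfeld twists of small
quantum groups. The way in which we combine the two product formulas is
borrowed from Williams' shift equivalence of matrices \cite{Wil}.

The applications are in \S\ref{sec:applications}. In characteristic zero, we
first show that every modular tensor category with a fiber functor is Witt
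equivalent to a modular fusion category. More precisely, every factorizable
ribbon Hopf algebra becomes a twist of a Drinfeld double after tensoring with
a semisimple one. We then give an intrinsic description of the modular tensor
categories that have a fiber functor. We end with the cases that our method
does not settle.


\section{Preliminaries}\label{sec:preliminaries}

Our terminology for tensor categories follows \cite{EGNO}. We write
$\overline{\C}$ for a braided category $\C$ with the reversed braiding, and
$F^{\ra}$ for the right adjoint of a functor $F$. A \emph{modular tensor
category} is a ribbon finite tensor category with trivial M\"uger center; it
need not be semisimple.

\subsection{Central quotients and local modules}

Let $A$ be a commutative algebra in a braided finite tensor category $\C$. We
make a right $A$-module $(M,a^M)$ into a bimodule by the left action
$a^M\circ c_{M,A}^{-1}$. Then $\C_A$ is a monoidal category under $\otimes_A$.
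Forgetting the right action identifies $\C_A$ with the category ${}_A\C$ of
left modules. Under this identification, tensoring on the right with the free
module $X\otimes A$ becomes $M\mapsto M\otimes X$.

A \emph{central quotient} of $\C$ is a surjective tensor functor $F:\C\to\D$
to a finite tensor category, together with a braided lift $\C\to\Z(\D)$. We
denote the half-braidings of the lift by
\[
  \sigma_{X,M}:F(X)\otimes M\longrightarrow M\otimes F(X).
\]
Call $Z\in\D$ \emph{local} if there is a natural isomorphism
$\tau_{M,Z}:M\otimes Z\to Z\otimes M$ whose inverse is a half-braiding on $Z$
and which satisfies
\begin{equation}\label{eq:local}
  \tau_{F(X),Z}=\sigma_{X,Z}\qquad(X\in\C).
\end{equation}
Since $F$ is surjective, $\tau$ is unique. The local objects form a full
subcategory $\D^{\loc}$, which is braided by $\tau$. Its reverse is the
M\"uger centralizer of $\C$ in $\Z(\D)$.

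\begin{lemma}\label{lem:local}
Let $\C$ be nondegenerate.
\begin{enumerate}
  \item If $A$ is a commutative simple algebra, then the free-module functor
  $\C\to\C_A$ is a central quotient, and its local objects are the local
  $A$-modules. Every central quotient $F$ is equivalent to one of this form,
  with $A=F^{\ra}(\unit)$.
  \item For a central quotient $\C\to\D$, the category $\D^{\loc}$ is
  nondegenerate, and the two embeddings into $\Z(\D)$ give a braided
  equivalence $\C\boxtimes\overline{\D^{\loc}}\simeq\Z(\D)$. In particular,
  \[
    \FP(\D)^2=\FP(\C)\,\FP(\D^{\loc}).
  \]
  \item Let $A$ be a commutative simple algebra in $\C$, and let $E$ be one in
  $\C_A^{\loc}$. Then $E$ is a commutative simple algebra in $\C$. Moreover,
  $(\C_A)_E=\C_E$, and $(\C_A^{\loc})_E^{\loc}=\C_E^{\loc}$ as braided
  categories.
\end{enumerate}
\end{lemma}

\begin{proof}
Simple algebras are the same as indecomposable exact algebras
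\cite[Theorem~7.1]{CST}. Hence Part~(1) is
\cite[Theorems~5.5 and~5.13, Proposition~6.6]{SY}. Part~(2) is
\cite[Corollary~5.14]{SY}, or \cite[Theorem~4.8]{YS} over $\Vect$. For the
identifications in Part~(3), see \cite[Proposition~4.16]{FFRS} and
\cite[\S2.3]{Dav}. An ideal of $E$ in $\C$ is an $A$-submodule of a local
module. It is therefore an ideal in $\C_A^{\loc}$, so $E$ is simple in $\C$.
\end{proof}

\subsection{Relative Deligne products}

Let $\cA$ be a finite tensor category, and let $\M$ and $\N$ be finite right
and left $\cA$-module categories. The relative Deligne product
$\M\boxtimes_{\cA}\N$ is universal for balanced functors that are right exact
in each variable. For an algebra $E$ in $\cA$, the action functors induce
equivalences
\begin{equation}\label{eq:modules}
  \M\boxtimes_{\cA}\cA_E\simeq\M_E,
  \qquad
  {}_E\cA\boxtimes_{\cA}\N\simeq{}_E\N,
\end{equation}
where the right-hand sides are the categories of $E$-modules in $\M$ and $\N$
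\cite[\S3]{DSS}.

The internal Hom of $\M$ is defined by
$\Hom_{\cA}(V,\iHom(W,M))=\Hom_{\M}(W\otimes V,M)$. We call $W\in\M$ an
\emph{$\cA$-generator} if $W\otimes G$ is a projective generator of $\M$ for
some projective generator $G$ of $\cA$. Equivalently, $\iHom(W,-)$ is exact
and faithful. In this case, with $E=\iEnd_{\cA}(W)$, the functor
$W\otimes_E-:{}_E\cA\to\M$ is an equivalence of module categories
\cite[\S7.10]{EGNO}, \cite[\S2]{DSS}.

\begin{lemma}\label{lem:square}
Consider a commutative square of tensor functors between finite tensor
categories:
\[
\begin{tikzcd}
  \cA \arrow[r,"b"] \arrow[d,"a"'] & \Y \arrow[d,"y"] \\
  \X \arrow[r,"x"'] & \Q .
\end{tikzcd}
\]
Suppose that $W\in\X$ is an $\cA$-generator, that $x(W)$ is a $\Y$-generator,
and that the canonical algebra map
\[
  \kappa:b\bigl(\iEnd_{\cA}(W)\bigr)\longrightarrow\iEnd_{\Y}(x(W))
\]
is an isomorphism. Then $X\boxtimes Y\mapsto x(X)\otimes y(Y)$ defines an
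equivalence $\X\boxtimes_{\cA}\Y\simeq\Q$ of $(\X,\Y)$-bimodule categories.
\end{lemma}

\begin{proof}
Set $E=\iEnd_{\cA}(W)$. By \eqref{eq:modules}, we have
$\X\boxtimes_{\cA}\Y\simeq{}_{b(E)}\Y$. Under this equivalence, the bimodule
functor in the statement becomes
\[
  N\longmapsto x(W)\otimes_{yb(E)}y(N).
\]
Indeed, both functors are right exact, and both restrict to the balanced
functor $(V,Y)\mapsto x(W\otimes_{a(E)}a(V))\otimes y(Y)$ on
${}_E\cA\times\Y$. The displayed functor is an equivalence because $x(W)$ is a
$\Y$-generator and $\kappa$ is an isomorphism.
\end{proof}

\subsection{Factorizable Hopf algebras}

We refer to \cite{Rad2} for the standard results on Hopf algebras. Let
$(H,R)$ be quasitriangular and write $R=R^1\otimes R^2$. Our conventions are
\[
  \Delta^{\mathrm{op}}(h)R=R\Delta(h),\qquad
  (\Delta\otimes\id)(R)=R_{13}R_{23},\qquad
  (\id\otimes\Delta)(R)=R_{13}R_{12},
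\]
and the braiding is $c(v\otimes w)=R^2w\otimes R^1v$. We have
$R^{-1}=(S\otimes\id)(R)=(\id\otimes S^{-1})(R)$. Set
$K=H^{*\,\mathrm{cop}}$. The formulas
\[
  f_+(\xi)=(\xi\otimes\id)(R),\qquad f_-(\xi)=(\id\otimes\xi)(R^{-1})
\]
define Hopf algebra maps $f_\pm:K\to H$, whose images are $H_\pm$. Thus
\begin{equation}\label{eq:kernels}
  R\in H_-\otimes H_+,\qquad
  \dim H_+=\dim H_-,\qquad
  \ker f_\pm=H_\mp^{\perp}.
\end{equation}
We say that $R$ has \emph{full rank} if $f_+$, or equivalently $f_-$, is
bijective. The reversed braiding comes from $\overline R=R_{21}^{-1}$.
Replacing $R$ by $\overline R$ interchanges $f_+$ and $f_-$.

The Hopf algebra $H$ is \emph{factorizable} if $R_{21}R$ is a nondegenerate
tensor. This is equivalent to the nondegeneracy of $\Rep(H)$ \cite{Shi}, so it
holds for $R$ if and only if it holds for $\overline R$.

\begin{lemma}\label{lem:lang}
If $H$ is factorizable, then $H=H_-H_+$, and the linear map
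\[
  \ell:K\longrightarrow H,\qquad
  \ell(k)=f_+(k_{(1)})\,S\bigl(f_-(k_{(2)})\bigr),
\]
is bijective. Here $k_{(1)}\otimes k_{(2)}$ is the coproduct of $K$.
\end{lemma}

\begin{proof}
The right tensorands of $R_{21}R$ span $H$ and lie in $H_-H_+$. Since the
coproduct of $K$ is opposite to that of $H^*$, we have
\[
  (k\otimes\id)\bigl(\overline R\,\overline R_{21}\bigr)
  =f_-(k_{(2)})\,S^{-1}\bigl(f_+(k_{(1)})\bigr)
  =S^{-1}(\ell(k)).
\]
The tensor $\overline R\,\overline R_{21}$ is the flip of
$\overline R_{21}\overline R$, so it is nondegenerate.
\end{proof}


\section{Proof of the Main Theorem}\label{sec:main-theorem}

In this section, $(H,R)$ is a factorizable Hopf algebra and $\C=\Rep(H)$.

\subsection{The reduction step}

Set $H_\cap=H_+\cap H_-$ and $H'=(H_\cap)^{*\,\mathrm{cop}}$. Let $p:K\to H'$
be the restriction of linear forms. By \eqref{eq:kernels},
\begin{equation}\label{eq:pushout}
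  \ker p=\ker f_++\ker f_-.
\end{equation}
Hence there are surjective Hopf algebra maps $\pi_\pm:H_\pm\to H'$ with
$\pi_\pm f_\pm=p$. Let $\{e_i\}$ be a basis of $H_\cap$, with dual basis
$\{e^i\}$ of $H'$. The equality $\pi_+f_+=p$ says that
\begin{equation}\label{eq:canonical}
  (\id\otimes\pi_+)(R)=\sum_i e_i\otimes e^i.
\end{equation}
Define
\[
  R':=\sum_i\pi_+(e_i)\otimes e^i\in H'\otimes H'.
\]

Since $R\in H\otimes H_+$, the formula
$\sigma_{X,M}(x\otimes m)=R^2m\otimes R^1x$ makes sense for $X\in\C$ and
$M\in\Rep(H_+)$. It makes the restriction functor $\C\to\Rep(H_+)$ a central
quotient. In the same way, $\overline R$ makes $\overline{\C}\to\Rep(H_-)$ a
central quotient.

\begin{lemma}\label{lem:reduction}
The following statements hold.
\begin{enumerate}
  \item The pair $(H',R')$ is a factorizable Hopf algebra, and pullback along
  $\pi_+$ is a braided equivalence $\Rep(H')\simeq\Rep(H_+)^{\loc}$. Moreover,
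  \begin{equation}\label{eq:dimension}
    \dim H\cdot\dim H_\cap=\dim H_+\cdot\dim H_-.
  \end{equation}
  \item We have $\overline{R'}=\sum_i\pi_-(e_i)\otimes e^i$, and pullback
  along $\pi_-$ is a braided equivalence
  $\overline{\Rep(H')}\simeq\Rep(H_-)^{\loc}$.
  \item Let $f'_\pm:K'\to H'$ be the maps attached to $(H',R')$. There is a
  Hopf algebra isomorphism $\iota:K'\to H_\cap$ with
  $f'_+=\pi_-\iota$ and $f'_-=\pi_+\iota$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The element \eqref{eq:canonical} lies in $H_+\otimes H'$. For
$Z\in\Rep(H')$ and $M\in\Rep(H_+)$, we may therefore set
$\tau_{M,Z}(m\otimes z)=\sum_ie^iz\otimes e_im$. The axioms for $R$ show that
$\tau_{-,Z}^{-1}$ is a half-braiding, and \eqref{eq:local} follows from
\eqref{eq:canonical}. Hence $Z$ is local.

Conversely, let $Z\in\Rep(H_+)$ be local. By \eqref{eq:local}, the map
$\sigma_{H,Z}$ is natural with respect to all $H_+$-linear endomorphisms of
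the regular module $H$. As $H_+$ is self-injective, there is an $H_+$-linear
projection $e$ of $H$ onto $H_+$. Naturality at $1\otimes z$ gives
\[
  R^2z\otimes R^1=R^2z\otimes e(R^1)\qquad(z\in Z).
\]
This element lies in both $Z\otimes H_-$ and $Z\otimes H_+$, and hence in
$Z\otimes H_\cap$. Thus $Z$ is annihilated by $f_+(H_\cap^\perp)=\ker\pi_+$.

We conclude that $\Rep(H_+)^{\loc}=\Rep(H')$, with the braiding given by $R'$.
By Lemma~\ref{lem:local}(2), the pair $(H',R')$ is factorizable and
\eqref{eq:dimension} holds.

(2) Let $x,y\in H_\cap$. Write $y=f_+(\xi)$ and $S(x)=f_-(\eta)$, so that
$x=(\id\otimes\eta)(R)$. Then
\[
  \langle\pi_+(y),x\rangle=\xi(x)=(\xi\otimes\eta)(R)=\eta(y)
  =\langle\pi_-(Sx),y\rangle.
\]
In other words,
\begin{equation}\label{eq:two-forms}
  R'=\sum_i\pi_+(e_i)\otimes e^i=\sum_ie^i\otimes\pi_-(Se_i).
\end{equation}
Applying $\id\otimes S^{-1}$ and the flip gives the formula for
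$\overline{R'}$. The equivalence is now Part~(1) for $(H,\overline R)$.

(3) The map $x\mapsto\ev_x$ identifies $K'=(H')^{*\,\mathrm{cop}}$ with
$(H_\cap)^{\mathrm{op},\mathrm{cop}}$. Hence $\iota(\ev_x):=S(x)$ is a Hopf
algebra isomorphism. The second expression in \eqref{eq:two-forms} gives
$f'_+(\ev_x)=\pi_-(Sx)$. The first, together with
$(R')^{-1}=(S\otimes\id)(R')$, gives $f'_-(\ev_x)=\pi_+(Sx)$.
\end{proof}

Set $H^{(0)}=H$ and $H^{(i+1)}=(H^{(i)})'$. If $R$ does not have full rank,
then $\dim H'\leq\dim H_+<\dim H$. If it does, then $\pi_+$ is an isomorphism
$(H,R)\cong(H',R')$. Let $n$ be the least index for which the $R$-matrix of
$H^{(n)}$ has full rank. The \emph{Cartan part} of $H$ is $T:=H^{(n)}$, and we
denote its $R$-matrix by $R_T$.

\subsection{Two product formulas}

Set
\[
  \C'=\Rep(H'),\qquad \X=\Rep(H_+),\qquad \Y=\Rep(H_-),\qquad \Q=\Rep(K).
\]
Restriction and pullback make $\X$ a $(\C,\C')$-bimodule category and $\Y$ a
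$(\C',\C)$-bimodule category. We let $\C$ act on $\Q$ through $f_+$ on the
left and through $f_-$ on the right. Let $\Q'$ be the analogous $\C'$-bimodule
category for $H'$.

\begin{lemma}\label{lem:products}
There are equivalences of bimodule categories
\[
  \X\boxtimes_{\C'}\Y\simeq\Q,
  \qquad
  \Y\boxtimes_{\C}\X\simeq\Q',
\]
each of which sends $\unit\boxtimes\unit$ to $\unit$.
\end{lemma}

\begin{proof}
For the first equivalence, regard $\X$, $\Y$ and $\C'$ as tensor subcategories
of $\Q$ by pullback along $f_+$, $f_-$ and $p$. Then $\X\cap\Y=\C'$ by
\eqref{eq:pushout}. We apply Lemma~\ref{lem:square} to these inclusions, with
$W$ the regular module $H_+$. It is a $\C'$-generator of $\X$, because its
tensor product with any module is free.

We claim that $H_+\otimes H_-$ is a projective generator of $\Q$. Let $K$ act
on $H$ by $k\cdot h=f_+(k_{(1)})\,h\,S(f_-(k_{(2)}))$. Then $\ell:K\to H$ is
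an isomorphism of $K$-modules by Lemma~\ref{lem:lang}. It follows that
\[
  \mu:H_+\otimes H_-\longrightarrow K,\qquad
  \mu(x\otimes y)=\ell^{-1}(xS(y)),
\]
is $K$-linear. It satisfies $\mu(1\otimes1)=1$ and
$\varepsilon\mu=\varepsilon\otimes\varepsilon$. In particular, $\mu$ is
surjective, so $H_+\otimes H_-$ is a generator. Now consider the composite
\[
  H_+\otimes H_+\otimes H_-\otimes H_-
  \xrightarrow{\ \id\otimes\mu\otimes\id\ }
  H_+\otimes K\otimes H_-
  \xrightarrow{\ \id\otimes\varepsilon\otimes\id\ }
  H_+\otimes H_-.
\]
It is the tensor product of $\id\otimes\varepsilon:H_+\otimes H_+\to H_+$ and
$\varepsilon\otimes\id:H_-\otimes H_-\to H_-$. These two maps split, in $\X$
and in $\Y$ respectively. Hence $H_+\otimes H_-$ is a direct summand of the
projective module $H_+\otimes K\otimes H_-$. This proves the claim, and shows
that $W$ is a $\Y$-generator of $\Q$.

Let $W^\vee$ be the dual of $W$ for which
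$\Hom(W\otimes V,W)=\Hom(V,W^\vee\otimes W)$. Then $\iEnd_{\C'}(W)$ and
$\iEnd_{\Y}(W)$ are the largest subobjects of $W^\vee\otimes W$ that lie in
$\C'$ and in $\Y$, and $\kappa$ is the inclusion. Every subobject of
$W^\vee\otimes W$ lies in $\X$. Since $\X\cap\Y=\C'$, the map $\kappa$ is an
isomorphism. This gives the first equivalence.

For the second, apply Lemma~\ref{lem:square} to the restriction functors
\[
\begin{tikzcd}
  \Rep(H) \arrow[r] \arrow[d] & \Rep(H_+) \arrow[d] \\
  \Rep(H_-) \arrow[r] & \Rep(H_\cap),
\end{tikzcd}
\]
with $W$ the trivial $H_-$-module. Both generator conditions follow from the
Nichols--Zoeller freeness theorem. The map $\kappa$ is the restriction of
linear forms
\[
  \Hom_{H_-}(H,\kk)\longrightarrow\Hom_{H_\cap}(H_+,\kk).
\]
It is injective because $H=H_-H_+$. Its source and target have dimensions
$\dim H/\dim H_-$ and $\dim H_+/\dim H_\cap$, which are equal by
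\eqref{eq:dimension}. Thus $\Y\boxtimes_{\C}\X\simeq\Rep(H_\cap)$, where $\C'$
acts through $\pi_-$ on the left and through $\pi_+$ on the right. By
Lemma~\ref{lem:reduction}(3), this bimodule category is $\Q'$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}(1)}

Let $\C_i$, $\X_i$, $\Y_i$ and $\Q_i$ be the categories attached to $H^{(i)}$.
Thus $\C_0=\C$ and $\C_n=\Rep(T)$. Put
\[
  \X_{[i]}=\X_0\boxtimes_{\C_1}\cdots\boxtimes_{\C_{i-1}}\X_{i-1},
  \qquad
  \Y_{[i]}=\Y_{i-1}\boxtimes_{\C_{i-1}}\cdots\boxtimes_{\C_1}\Y_0,
\]
with $\X_{[0]}=\Y_{[0]}=\C$. In any such product, we call
$\unit\boxtimes\cdots\boxtimes\unit$ the \emph{base object}.

\begin{lemma}\label{lem:opposite}
There are commutative simple algebras $A$ and $A_-$ in $\C$ such that
$\C_A^{\loc}\simeq\Rep(T)$ as braided categories, and such that
\[
  \C_A^{\loc}\longrightarrow{}_{A_-}\C_A,\qquad Z\longmapsto A_-\otimes Z,
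\]
is an equivalence of categories.
\end{lemma}

\begin{proof}
We construct by induction a commutative simple algebra $A^{(i)}$ in $\C$, a
braided equivalence $\C_i\simeq\C_{A^{(i)}}^{\loc}$, and an equivalence of
$(\C,\C_i)$-bimodule categories
\begin{equation}\label{eq:plus}
  \X_{[i]}\simeq\C_{A^{(i)}}
\end{equation}
that sends the base object to $A^{(i)}$. Here $\C_i$ acts on the right-hand
side by $\otimes_{A^{(i)}}$. Start with $A^{(0)}=\unit$. By
Lemmas~\ref{lem:local}(1) and~\ref{lem:reduction}(1), there is a commutative
simple algebra $E_i$ in $\C_i$ such that $\X_i\simeq(\C_i)_{E_i}$ and the
local modules correspond to $\C_{i+1}$. Transport $E_i$ to
$\C_{A^{(i)}}^{\loc}$, and let $A^{(i+1)}$ be the resulting algebra in $\C$.
By \eqref{eq:modules} and Lemma~\ref{lem:local}(3), the functor
$M\boxtimes N\mapsto M\otimes_{A^{(i)}}N$ is an equivalence
\[
  \C_{A^{(i)}}\boxtimes_{\C_i}(\C_i)_{E_i}\simeq\C_{A^{(i+1)}}.
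\]
It commutes with the left action of $\C$ and with the right action of
$\C_{i+1}\simeq\C_{A^{(i+1)}}^{\loc}$. This completes the induction.

Apply the same construction to the central quotients
$\overline{\C_i}\to\Y_i$, using Lemma~\ref{lem:reduction}(2) and viewing all
modules as left modules. Commutativity of an algebra is unaffected by
reversing the braiding. We obtain commutative simple algebras $A_-^{(i)}$ in
$\C$ and equivalences of $(\C_i,\C)$-bimodule categories
\begin{equation}\label{eq:minus}
  \Y_{[i]}\simeq{}_{A_-^{(i)}}\C
\end{equation}
that send the base object to $A_-^{(i)}$.

Set $A=A^{(n)}$ and $A_-=A_-^{(n)}$. By \eqref{eq:modules}, \eqref{eq:plus}
and \eqref{eq:minus}, we have
$\Y_{[n]}\boxtimes_{\C}\X_{[n]}\simeq{}_{A_-}\C_A$, and the base object
corresponds to $A_-\otimes A$. The functor in the statement is therefore the
right action of $\C_n$ on the base object.

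We now compute this product in a second way. Let $\Q_i^{\,m}$ be the $m$-fold
product of $\Q_i$ over $\C_i$, with $\Q_i^{\,0}=\C_i$. We claim that
\begin{equation}\label{eq:shift}
  \Y_{[i]}\boxtimes_{\C}\X_{[i]}\simeq\Q_i^{\,i}
\end{equation}
as $\C_i$-bimodule categories with base object. This is clear for $i=0$. If it
holds for $i$, then the two formulas of Lemma~\ref{lem:products} give
\[
\begin{aligned}
  \Y_{[i+1]}\boxtimes_{\C}\X_{[i+1]}
  &\simeq\Y_i\boxtimes_{\C_i}\Q_i^{\,i}\boxtimes_{\C_i}\X_i\\
  &\simeq\Y_i\boxtimes_{\C_i}(\X_i\boxtimes_{\C_{i+1}}\Y_i)^{i}
    \boxtimes_{\C_i}\X_i\\
  &\simeq(\Y_i\boxtimes_{\C_i}\X_i)^{i+1}
  \simeq\Q_{i+1}^{\,i+1}.
\end{aligned}
\]
This proves \eqref{eq:shift}.

For $T$, the map $f_-$ is an isomorphism. Hence the right action on $\unit$ is
an equivalence $\C_n\to\Q_n$ of right module categories. It follows that
$M\mapsto\unit\boxtimes M$ is an equivalence $\M\to\Q_n\boxtimes_{\C_n}\M$ for
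every finite left module category $\M$. By induction on $m$, the right action
on the base object is an equivalence $\C_n\to\Q_n^{\,m}$. The case $m=n$
proves the lemma.
\end{proof}

Set $\D=\C_A$, let $F:\C\to\D$ be the free-module functor, and identify
$\D^{\loc}$ with $\Rep(T)$. The next lemma completes the proof of Part~(1).
Its last assertion will be needed for Part~(2).

\begin{lemma}\label{lem:retraction}
There is a tensor functor $\Pi:\D\to\Rep(T)$ whose restriction to $\Rep(T)$ is
monoidally isomorphic to the identity. Under the resulting identifications,
\begin{equation}\label{eq:compatible}
  \Pi(\tau_{M,Z})=c_{\Pi(M),Z}\qquad(M\in\D,\ Z\in\Rep(T)).
\end{equation}
\end{lemma}

\begin{proof}
In this proof, $\otimes$ denotes the tensor product of $\D$. The object
$E=F(A_-)$ is a commutative algebra in $\Z(\D)$, with half-braiding
$\sigma_M:=\sigma_{A_-,M}$. The category ${}_{A_-}\C_A$ is the category
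${}_E\D$ of left $E$-modules. A left $E$-module $(N,l)$ is a bimodule with
right action $l\circ\sigma_N^{-1}$. In this way ${}_E\D$ is a monoidal
category under $\otimes_E$, and
\[
  U=E\otimes-:\D\longrightarrow{}_E\D
\]
is an exact, faithful, strong monoidal functor; compare \cite[\S5]{BN}. By
Lemma~\ref{lem:opposite}, its restriction $U_0$ to $\D^{\loc}$ is an
equivalence. Define $\Pi=U_0^{-1}U$.

Let $Z$ be local and let $(N,l)\in{}_E\D$. We have
$N\otimes_EU(Z)\cong N\otimes Z$, with action $l\otimes\id$. We also have
$U(Z)\otimes_EN\cong Z\otimes N$, with action
$(\id\otimes l)(\sigma_Z\otimes\id)$. By \eqref{eq:local},
\begin{equation}\label{eq:hexagon}
  \tau_{E\otimes M,Z}=(\sigma_Z\otimes\id_M)(\id_E\otimes\tau_{M,Z})
  \qquad(M\in\D).
\end{equation}
Take $M=N$ and use the naturality of $\tau$ with respect to $l$. This shows
that $\tau_{N,Z}$ is $E$-linear. Hence it defines a morphism
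\[
  \widetilde\tau_N:N\otimes_EU(Z)\longrightarrow U(Z)\otimes_EN
\]
that is natural in $N\in{}_E\D$. For a free module $N=U(M)$,
equation~\eqref{eq:hexagon} says that $\widetilde\tau_{U(M)}=U(\tau_{M,Z})$,
under the monoidal structure of $U$.

Apply the naturality of $\widetilde\tau$ to the isomorphism
$U(M)\cong U(\Pi(M))$. It identifies $U(\tau_{M,Z})$ with
$U(\tau_{\Pi(M),Z})$. Since $\tau$ restricts to the braiding of $\Rep(T)$,
this is \eqref{eq:compatible}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}(2)}\label{subsec:triangular}

Let $\omega:\Rep(T)\to\Vect$ be the forgetful functor. Tannaka reconstruction
gives Hopf algebras
\[
  P=\End(\omega\Pi),\qquad L=\End(\omega\Pi F),
\]
with $\D\simeq\Rep(P)$ and $\C\simeq\Rep(L)$. The braiding of $\C$ gives an
$R$-matrix $R_L$, and $(L,R_L)$ is isomorphic to a Drinfeld twist of $(H,R)$
\cite[Theorem~2.2]{NS}. The functors $\Pi$ and $F$ are surjective, so they
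give inclusions of Hopf algebras $T\subseteq P\subseteq L$. The inclusion
$\Rep(T)\subseteq\D$ gives a Hopf algebra map $\rho_+:P\to T$ with
$\rho_+|_T=\id$.

The isomorphism $\sigma_{X,M}$ is natural in $X\in\Rep(L)$ and $M\in\Rep(P)$,
and it extends the braiding. Hence $R_L\in L\otimes P$, that is,
$L_+\subseteq P$. For $Z\in\Rep(T)$, equations \eqref{eq:local} and
\eqref{eq:compatible} give $\Pi(\sigma_{X,Z})=c_{\Pi F(X),Z}$. This means that
\begin{equation}\label{eq:projected}
  (\id\otimes\rho_+)(R_L)=R_T.
\end{equation}
As $R_T$ has full rank, it follows that $T\subseteq L_-$.

We have $L=L_-L_+=L_-P$, so the multiplication $L_-\otimes_TP\to L$ is
surjective. Lemma~\ref{lem:local}(2) and the Nichols--Zoeller theorem give
\[
  (\dim P)^2=\dim L\cdot\dim T\leq\dim L_-\cdot\dim P
  =\dim L_+\cdot\dim P\leq(\dim P)^2.
\]
Thus equality holds throughout. We conclude that $L_+=P$ and that the
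multiplication is a bijection
\begin{equation}\label{eq:amalgam}
  L_-\otimes_TL_+\xrightarrow{\ \sim\ }L.
\end{equation}
By \eqref{eq:dimension} for $L$, we have $\dim(L_+\cap L_-)=\dim T$. Hence
$L_+\cap L_-=T$.

Next, let $\pi_\pm:L_\pm\to L'$ be the maps of the reduction step for $L$. By
\eqref{eq:projected}, a form $\xi\in L^*$ satisfies $\rho_+f_+(\xi)=0$ if and
only if it vanishes on $T$. Therefore $\ker\pi_+=\ker\rho_+$, and $\pi_+|_T$
is bijective. By Lemma~\ref{lem:reduction}(3), the maps $\pi_+|_T$ and
$\pi_-|_T$ are the maps $f'_-$ and $f'_+$ for $L'$, up to the isomorphism
$\iota$. These have the same rank, so $\pi_-|_T$ is also bijective. We obtain
a Hopf algebra map
\[
  \rho_-=(\pi_-|_T)^{-1}\pi_-:L_-\longrightarrow T,\qquad \rho_-|_T=\id.
\]

Define
\[
  B=\{b\in L_+ : b_{(1)}\otimes\rho_+(b_{(2)})=b\otimes1\},
\]
and define $B_-\subseteq L_-$ in the same way from $\rho_-$. By Radford's
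theorem on Hopf algebras with a projection, the multiplications
$T\otimes B\to L_+$ and $B_-\otimes T\to L_-$ are bijective. Together with
\eqref{eq:amalgam}, this gives the triangular decomposition of $L$. The
dimension formula follows, since $\dim L_+=\dim L_-$.

The same theorem shows that $L_+=B\#T$. Here $B$ is a Hopf algebra in
Yetter--Drinfeld modules over $T$, with the adjoint action $\triangleright$ and
the coaction $b\mapsto\rho_+(b_{(1)})\otimes b_{(2)}$. For $b\in B$, apply
$\id\otimes\rho_+$ to the identity $\Delta^{\mathrm{op}}(b)R_L=R_L\Delta(b)$
in $L\otimes P$. By \eqref{eq:projected}, we get
\[
  b_{(2)}\otimes\rho_+(b_{(1)})=R_T(b\otimes1)R_T^{-1}
  =(R_T^1\triangleright b)\otimes R_T^2.
\]
Thus the coaction is the one induced by $R_T$. Hence $B$ is a Hopf algebra in
the braided category $\Rep(T)$, and $\D$ is the category of $B$-modules in
$\Rep(T)$.

In this description, $\Pi$ is the forgetful functor and the local objects are
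the trivial $B$-modules. By \eqref{eq:compatible}, the half-braiding of a
local object $Z$ is $c_{-,Z}^{-1}$. The M\"uger centralizer of these objects
in $\Z(\D)$ is the relative center of $\D$ over $\Rep(T)$. It is braided
equivalent to ${}^B_B\YD(\Rep(T))$ by \cite{Bes}, \cite[\S3]{Lau}; see also
\cite[\S4]{LW1}. By Lemma~\ref{lem:local}(2), the same centralizer is $\C$.
\qed

\subsection{Proof of Theorem~\ref{thm:main}(3)}\label{subsec:cartan}

The maps $f_\pm$ attached to $T$ are isomorphisms, so $\varphi=f_-f_+^{-1}$ is
a Hopf algebra automorphism of $T$. By Lemma~\ref{lem:lang}, the map
\begin{equation}\label{eq:lang}
  T\longrightarrow T,\qquad h\longmapsto h_{(1)}S\bigl(\varphi(h_{(2)})\bigr),
\end{equation}
is bijective. In particular, the Lang map $g\mapsto g\varphi(g)^{-1}$ is
injective on the grouplike elements of $T$.

The distinguished grouplike element of $T$ is fixed by every Hopf algebra
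automorphism, so it equals $1$. The same holds for $T^*\cong T^{\mathrm{cop}}$.
Radford's formula for the fourth power of the antipode now gives $S^4=\id$ on
$T$.

Suppose that $H$ is ribbon. Then $\C\simeq\Rep(L)$ is pivotal, so there is a
grouplike element $g\in L$ with $gh=S^2(h)g$ for all $h\in L$. By
\eqref{eq:amalgam}, the formula
\[
  \rho(xy)=\rho_-(x)\rho_+(y)\qquad(x\in L_-,\ y\in L_+)
\]
defines a map of $T$-bimodules $\rho:L\to T$. It is a coalgebra map, because
its composite with the surjective coalgebra map $L_-\otimes L_+\to L$ is one.
Therefore $g_0=\rho(g)$ is grouplike and
\[
  S^2(h)=g_0hg_0^{-1}\qquad(h\in T).
\]

Since $\varphi$ commutes with $S$, the element $\varphi(g_0)$ also implements
$S^2$. Hence $g_0\varphi(g_0)^{-1}$ belongs to the finite group $\Gamma$ of
central grouplike elements of $T$. The Lang map sends $\Gamma$ injectively,
and thus bijectively, to itself. Choose $z\in\Gamma$ with
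$z\varphi(z)^{-1}=g_0\varphi(g_0)^{-1}$. Injectivity on all grouplike elements
gives $g_0=z$. Thus $g_0$ is central, and $S^2=\id$ on $T$.

Finally, $\dim T$ divides $\dim H$ by Part~(2). If $\dim H\neq0$ in $\kk$,
then $\operatorname{Tr}(S^2|_T)=\dim T\neq0$. By the Larson--Radford trace
criterion, $T$ is semisimple and cosemisimple. \qed

\begin{remark}\label{rem:odd}
Suppose that $\operatorname{char}\kk=0$ and that $\dim T$ is odd; this holds,
for example, when $\dim H$ is odd. Then no ribbon structure is needed. Indeed,
$S^4=\id$ implies that $\operatorname{Tr}(S^2|_T)$ is an odd integer, so $T$
is semisimple.
\end{remark}

\begin{remark}
The hypothesis $\dim H\neq0$ cannot be removed. In characteristic $p>2$, take
$H=\kk[x]/(x^p)$ with $x$ primitive and $R=\sum_{j<p}x^j\otimes x^j/j!$. This
Hopf algebra is factorizable and ribbon, and it is its own Cartan part. Its
Witt class has no semisimple representative \cite[Theorem~C]{YWZ}.
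\end{remark}


\section{Applications}\label{sec:applications}

From now on, $\kk$ has characteristic zero.

\subsection{Witt classes and Drinfeld doubles}

\begin{corollary}\label{cor:witt}
Let $H$ be a factorizable Hopf algebra that is ribbon or has odd dimension,
and let $T$ be its Cartan part. Then $\Rep(H)$ is Witt equivalent to the
modular fusion category $\Rep(T)$. Moreover, there is a Hopf algebra $P$ whose
Drinfeld double is isomorphic, as a quasitriangular Hopf algebra, to a twist
of $(H,R)\otimes(T,\overline{R_T})$.
\end{corollary}

\begin{proof}
The Hopf algebra $T$ is semisimple by Theorem~\ref{thm:main}(3) and
Remark~\ref{rem:odd}. It is then involutory, so $\Rep(T)$ is modular. The Witt
equivalence follows from Theorem~\ref{thm:main}(1) and
\cite[Corollary~4.12]{YS}. For $P=B\#T$, Lemma~\ref{lem:local}(2) gives a
braided equivalence
\[
  \Z(\Rep(P))\simeq\Rep(H)\boxtimes\overline{\Rep(T)}.
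\]
By \cite[Theorem~2.2]{NS}, it comes from a twist.
\end{proof}

The next statement shows that the semisimplicity does not depend on our
particular choice of algebra.

\begin{corollary}\label{cor:maximal}
Let $\C$ be a modular tensor category over $\mathbb C$ with a fiber functor.
Let $E$ be a commutative simple algebra in $\C$ that is not properly contained
in another one. Then $\C_E^{\loc}$ is semisimple.
\end{corollary}

\begin{proof}
By Lemma~\ref{lem:local}(3), the only commutative simple algebra in
$\C_E^{\loc}$ is the unit. Thus $\C_E^{\loc}$ is completely anisotropic. It is
Witt equivalent to $\C$, and hence to a fusion category by
Corollary~\ref{cor:witt}. A completely anisotropic category with this property
is semisimple \cite[Corollary~5.19]{OU}.
\end{proof}

\subsection{Modular categories with a fiber functor}

We call an autoequivalence of a fusion category \emph{fixed-point-free} if the
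unit is the only simple object that it fixes up to isomorphism.

\begin{theorem}\label{thm:fiber}
For a modular tensor category $\C$, the following conditions are equivalent:
\begin{enumerate}
  \item $\C$ has a fiber functor.
  \item There are a modular fusion category $\cS$ with a fixed-point-free
  braided autoequivalence, a Hopf algebra $B$ in $\cS$, and a braided
  equivalence $\C\simeq{}^B_B\YD(\cS)$.
\end{enumerate}
\end{theorem}

\begin{proof}
Assume (1), so that $\C=\Rep(H)$ for a factorizable ribbon Hopf algebra $H$.
By Theorem~\ref{thm:main}, it suffices to find a fixed-point-free braided
autoequivalence of $\cS=\Rep(T)$. Consider the automorphism $\varphi$ of
\S\ref{subsec:cartan}. The maps $\pi_\pm$ attached to $T$ are isomorphisms,
and $\varphi=\pi_-^{-1}\pi_+$. By Lemma~\ref{lem:reduction}(1) and~(2), both
$\pi_+$ and $\pi_-$ carry $R_T$ to the $R$-matrix of $T'$. Hence $\varphi$
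preserves $R_T$ and defines a braided autoequivalence of $\cS$.

Let $T$ act on itself by $h\cdot x=h_{(1)}xS(\varphi(h_{(2)}))$. By the
bijectivity of \eqref{eq:lang}, this module is free of rank one. Its space of
invariants is therefore one-dimensional. This space is
\[
  \{x\in T: hx=x\varphi(h)\text{ for all }h\in T\}.
\]
As $T$ is semisimple, its dimension is the number of simple modules fixed by
$\varphi$. This proves (2).

Assume (2), and let $\psi$ be the given autoequivalence. We use the known
description of the rank of the module category attached to $\psi$; compare
\cite{Bis}. The canonical Lagrangian algebra of
$\Z(\cS)\simeq\cS\boxtimes\overline{\cS}$ is $\bigoplus_XX\boxtimes X^*$, where
$X$ runs over the simple objects. Its image under $\psi\boxtimes\id$ is again
Lagrangian, so it corresponds to an indecomposable semisimple $\cS$-module
category $\M$. The underlying object in $\cS$ of the Lagrangian algebra of $\M$
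is $\bigoplus_M\iEnd(M)$, where $M$ runs over the simple objects of $\M$
\cite[\S4.2]{DMNO}. The number of simple objects of $\M$ is therefore
\[
  \sum_X\dim\Hom_{\cS}\bigl(\unit,\psi(X)\otimes X^*\bigr)=1.
\]
Thus $\M\simeq\Vect$, and $\cS$ has a fiber functor. Composing it with the
forgetful functor ${}^B_B\YD(\cS)\to\cS$ proves (1).
\end{proof}

\subsection{Remaining cases}

Three questions are not settled here.

First, for a factorizable Hopf algebra of even dimension without a ribbon
structure, we have not shown that $T$ is semisimple. Theorem~\ref{thm:main}
reduces this case to Hopf algebras $T\cong T^{*\,\mathrm{cop}}$ with $S^4=\id$
and with an automorphism for which \eqref{eq:lang} is bijective. We know of no
nonsemisimple example in characteristic zero.

Second, the reduction step uses the fiber functor. It does not apply to
quasi-Hopf algebras, so we do not know whether every integral modular tensor
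category is Witt equivalent to a fusion category.

Third, we have not determined which Witt classes of fusion categories occur. A
positive answer to the question of Etingof, Nikshych and Ostrik \cite{ENO},
whether every weakly integral fusion category is weakly group-theoretical,
would apply to $\Rep(T)$. By Corollary~\ref{cor:witt}, it would then cover the
Witt classes of all factorizable ribbon Hopf algebras, semisimple or not.


\end{document}
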